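\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cl}{\mathrm{cl}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\SSS}{\mathbf{S}}
\newcommand{\KK}{\mathcal{K}}

\begin{document}

\title{Weak index equals Borel rank, and neither is computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the weak index hierarchy and the Borel hierarchy agree on all weakly recognizable languages of infinite trees, as conjectured by Duparc and Murlak. More generally, two B\"uchi languages that can be separated by a $\Pi^0_n$ set can be separated by a weak $(0,n)$-automaton. We also show that the weak index problem is undecidable: for each $n\geq 3$, no algorithm tells whether a weak automaton is equivalent to a weak $(0,n)$-automaton. The bound on $n$ is optimal.
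\end{abstract}

\maketitle

\section{Introduction}

Weak alternating automata on infinite trees capture the properties expressible in weak monadic second order logic. The complexity of such a property can be measured in two ways. One can count the ranks needed by a weak automaton recognizing it, which gives the \emph{weak index}. One can also forget about automata and locate the language in the Borel hierarchy. Skurczy\'nski \cite{skurcz} found weakly recognizable languages on all finite Borel levels. Duparc and Murlak \cite{dm} showed that the language of a weak $(0,n)$-automaton is always in $\Pi^0_n$, and conjectured that for weakly recognizable languages the converse holds as well.

Murlak \cite{murlak} confirmed the conjecture for deterministic languages. He also showed that their weak index is computable, and that it is attained by an automaton with quadratically many states. Facchini, Murlak, and Skrzypczak \cite{fms} extended all three statements to game automata. Without restrictions on the automata, the question was settled only on the lowest levels: Cavallari, Michalewski, and Skrzypczak \cite{cms} proved that a regular language is in $\Pi^0_2$ exactly when a weak $(0,2)$-automaton recognizes it, and that this is decidable. The classes below $\Pi^0_2$ are treated in \cite{bcps}. Skrzypczak and Walukiewicz \cite{sw} showed that a B\"uchi language is Borel only if it is weakly recognizable, but their result does not match the levels of the two hierarchies.

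In this paper we determine what remains of Murlak's theorem for arbitrary weak automata. The coincidence of the hierarchies holds in full, and follows from a separation theorem for B\"uchi languages. The algorithmic part fails from the third level on. For each $n\geq 3$ it is undecidable whether a weakly recognizable language is in $\Pi^0_n$, and no computable function bounds the size of an equivalent weak $(0,n)$-automaton. In particular, the Borel rank of a regular tree language cannot be computed.

\section{Automata}

Let $T$ be the set of trees $t\colon\{0,1\}^*\to\Sigma$ over a finite alphabet $\Sigma$. We write $t.v$ for the subtree of $t$ at $v$, and $a(t_0,t_1)$ for the tree with root label $a$ and immediate subtrees $t_0,t_1$. A \emph{cut} is a finite maximal antichain of nodes.

We use \emph{weak automata} as in \cite{murlak}. Each state belongs to Eve or to Adam and has a rank. A transition reads the current letter, changes the state without decreasing the rank, and either moves to a child or stays in place. Every state has a transition over every letter, so all plays are infinite. Eve wins a play if the rank at which it stabilizes is even, and a tree is accepted if she has a winning strategy. A \emph{$(\iota,\kappa)$-automaton} has all its ranks in $\{\iota,\dots,\kappa\}$.

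Let $\PP_n$ and $\SSS_n$ be the classes of languages recognized by weak $(0,n)$-automata and weak $(1,n+1)$-automata, respectively. Swapping the players and shifting the ranks shows that $\SSS_n$ consists of the complements of the languages from $\PP_n$. For $n\geq1$, the class $\PP_n$ is closed under finite unions and intersections, includes $\SSS_{n-1}$, and contains every language that depends on finitely many nodes only.

A \emph{transition system} is a finite set $Q$ with a relation $\Delta\subseteq Q\times\Sigma\times Q\times Q$. A \emph{run} from $q$ on $t$ is a map $\rho\colon\{0,1\}^*\to Q$ such that $\rho(\varepsilon)=q$ and $(\rho(v),t(v),\rho(v0),\rho(v1))\in\Delta$ for all $v$. Adding an initial state and a parity condition, we get a nondeterministic automaton. These automata recognize the \emph{regular} languages, which form a Boolean algebra with decidable equality \cite{rabin69}. A \emph{B\"uchi automaton} is a nondeterministic automaton that requires infinitely many accepting states on each branch. A language is weakly recognizable iff both it and its complement are B\"uchi languages, and also iff it is definable in weak monadic second order logic (WMSO). Formulas can be translated to weak automata effectively \cite{rabin70,mss}.

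Given a transition system, call a family of languages $(V_q)_{q\in Q}$ \emph{consistent} if each tree in $V_q$ has the form $a(t_0,t_1)$ with $t_0\in V_{q_0}$ and $t_1\in V_{q_1}$ for some $(q,a,q_0,q_1)\in\Delta$. Equivalently, each $t\in V_q$ has a run $\rho$ from $q$ such that $t.v\in V_{\rho(v)}$ for all $v$. We will need two simple properties of the classes $\PP_n$, $n\geq 1$.

\begin{lemma}\label{lem:safe}
If $P_q\in\PP_n$ for all $q\in Q$, then the greatest consistent family $(V_q)$ with $V_q\subseteq P_q$ consists of languages from $\PP_n$.
\end{lemma}

\begin{proof}
The language $V_q$ consists of the trees $t$ having a run $\rho$ from $q$ with $t.v\in P_{\rho(v)}$ for all $v$. To recognize it, use the elements of $Q$, and some auxiliary states, all with rank $0$. In the state $q$, Adam may start the automaton for $P_q$. If he does not, Eve picks a transition over the current letter and Adam picks a direction. If there is no such transition, the play goes to a sink of rank $1$.
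\end{proof}

\begin{lemma}\label{lem:root}
For $P\in\PP_n$ and $a\in\Sigma$ there are finitely many pairs $(P^j_0,P^j_1)$ of languages from $\PP_n$ such that
\[ a(t_0,t_1)\in P \iff \text{for all } j,\quad t_0\in P^j_0 \text{ or } t_1\in P^j_1 . \]
\end{lemma}

\begin{proof}
Take a weak $(0,n)$-automaton for $P$. Acceptance of $a(t_0,t_1)$ is a monotone Boolean function of the statements ``$t_d$ is accepted from the state $q$''. Write this function in conjunctive normal form.
\end{proof}

\section{Index and Topology}

The set $T$ carries the product topology. As usual, $\Sigma^0_1$ is the class of open sets, $\Pi^0_n$ consists of the complements of $\Sigma^0_n$ sets, and $\Sigma^0_{n+1}$ of the countable unions of $\Pi^0_n$ sets. We put $\Sigma^0_0=\{\emptyset\}$ and $\Pi^0_0=\{T\}$. A language is \emph{hard} for one of these classes if each subset of the Cantor space $2^\omega$ in the class is its inverse image under a continuous map. Since the hierarchy is strict, a $\Sigma^0_n$-hard or $\Pi^0_{n+1}$-hard language is not in $\Pi^0_n$ (see \cite{kechris}).

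Following Skurczy\'nski \cite{skurcz}, let
\[ \forall L=\{t : t.0^k1\in L \text{ for all } k\}. \]
This operation effectively preserves weak recognizability. It maps $\Pi^0_n$ into $\Pi^0_n$ and $\Sigma^0_n$ into $\Pi^0_{n+1}$. If $L$ is $\Sigma^0_n$-hard, then $\forall L$ is $\Pi^0_{n+1}$-hard: to reduce $\bigcap_k X_k$, place a reduction of $X_k$ in the node $0^k1$.

Let us state precisely the earlier results that we refer to.

\begin{theorem}[Duparc, Murlak \cite{dm}; see also \cite{murlak}]\label{thm:upper}
For all $n$, $\PP_n\subseteq\Pi^0_n$ and $\SSS_n\subseteq\Sigma^0_n$.
\end{theorem}

\begin{theorem}[Cavallari, Michalewski, Skrzypczak \cite{cms}; for $n<2$ see \cite{bcps}]\label{thm:low}
For $n\leq 2$ it is decidable whether a given regular language is in $\Pi^0_n$.
\end{theorem}

\begin{theorem}[Skrzypczak, Walukiewicz \cite{sw}]\label{thm:sw}
A B\"uchi language that is Borel is weakly recognizable.
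\end{theorem}

To reverse Theorem \ref{thm:upper} we have to turn an arbitrary $\Pi^0_n$ set into a finite automaton. A similar task is solved by Louveau's theorem \cite{louveau}: if two effectively analytic sets are separated by a $\Pi^0_n$ set, then they are separated by a $\Pi^0_n$ set with a hyperarithmetical code. Louveau's proof is a category argument in the Gandy--Harrington topology, and we borrow its plan, with B\"uchi languages in place of effectively analytic sets. The obstacle is that the closures arising in the argument need not be regular. We get around it by working in the Stone space of regular languages, where these closures still behave like states of a finite automaton.

\section{Ideal Trees}

Let $\Omega$ be the space of ultrafilters of the Boolean algebra of regular languages. We identify a regular language $L$ with the set $\{u\in\Omega: L\in u\}$. This identification respects inclusion and finite Boolean operations. The space $\Omega$ is compact, and its closed sets are the intersections of families of regular languages.

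An ultrafilter $u$ has subtrees: for $d=0,1$, let $u.d$ consist of those $L$ for which $\{t: t.d\in L\}\in u$. For $C_0,C_1\subseteq\Omega$ put
\[ a(C_0,C_1)=\{u\in\Omega : \{t: t(\varepsilon)=a\}\in u,\ u.0\in C_0,\ u.1\in C_1\}. \]
For regular languages this has the usual meaning. If $C_0$ and $C_1$ are nonempty, so is $a(C_0,C_1)$. Indeed, for $u_0\in C_0$ and $u_1\in C_1$, the languages $a(L_0,L_1)$ with $L_d\in u_d$ have the finite intersection property, and any ultrafilter $u$ containing them satisfies $u.d=u_d$.

For $n\geq1$ and $C\subseteq\Omega$, define the closed set
\[ \cl_n(C)=\bigcap\{P\in\PP_n : C\subseteq P\}\subseteq\Omega . \]
Since $\PP_n$ is closed under finite intersections, compactness gives the following.

\begin{lemma}\label{lem:compact}
If $\cl_n(C)$ is disjoint from a closed set $D\subseteq\Omega$, then some $P\in\PP_n$ contains $C$ and is disjoint from $D$. \qed
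\end{lemma}

Let $\KK$ be the least family of subsets of $\Omega$ that contains the regular languages and is closed under binary intersection and all the operations $\cl_n$. It is a countable family of closed sets.

A \emph{presentation} is a transition system $(Q,\Delta)$ together with closed sets $C_q\subseteq\Omega$, $q\in Q$, such that
\begin{itemize}
\item[(P1)] $a(C_{q_0},C_{q_1})\subseteq C_q$ for each $(q,a,q_0,q_1)\in\Delta$;
\item[(P2)] for all regular languages $U_q\supseteq C_q$ there is a consistent family of regular languages $V_q$ with $C_q\subseteq V_q\subseteq U_q$.
\end{itemize}

\begin{lemma}\label{lem:present}
Each member of $\KK$ is one of the sets of some presentation.
\end{lemma}

\begin{proof}
For a regular language, take a nondeterministic automaton recognizing it and let $C_q$ be the language accepted from $q$. Then (P1) holds, and in (P2) we can take $V_q=C_q$.

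Given presentations $(C_p)$ and $(D_q)$, consider the product of their transition systems with the sets $C_p\cap D_q$. Condition (P1) is clear. Let $U_{p,q}\supseteq C_p\cap D_q$ be regular. By compactness there are regular $U'_p\supseteq C_p$ and $U''_q\supseteq D_q$ such that $U'_p\cap U''_q\subseteq U_{p,q}$ for all $p,q$. Applying (P2) to them, we get consistent families $(V'_p)$ and $(V''_q)$. The family $(V'_p\cap V''_q)$ is as required.

Finally, let $(C_q)$ be a presentation. We claim that so is $(\cl_n(C_q))$, with the same transition system. For (P1), take a transition $(q,a,q_0,q_1)$ and $P\in\PP_n$ containing $C_q$, and apply Lemma \ref{lem:root}. For each $j$ we have $C_{q_0}\subseteq P^j_0$ or $C_{q_1}\subseteq P^j_1$, since otherwise $a(C_{q_0}\setminus P^j_0,\,C_{q_1}\setminus P^j_1)$ would be a nonempty subset of $C_q$ disjoint from $P$. These inclusions pass to the closures, so $a(\cl_n(C_{q_0}),\cl_n(C_{q_1}))\subseteq P$. As $P$ was arbitrary, (P1) follows.

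For (P2), let $U_q\supseteq\cl_n(C_q)$ be regular. By Lemma \ref{lem:compact} there are $P_q\in\PP_n$ with $C_q\subseteq P_q\subseteq U_q$. Let $(V_q)$ be the greatest consistent family with $V_q\subseteq P_q$. By (P2) for the original presentation, $C_q\subseteq V_q$. By Lemma \ref{lem:safe}, $V_q\in\PP_n$. Hence $\cl_n(C_q)\subseteq V_q\subseteq U_q$.
\end{proof}

An ultrafilter may contain a B\"uchi language and yet put off the accepting states beyond every finite depth. We now show that a member of $\KK$ cannot consist of such ultrafilters only.

Fix a B\"uchi automaton, and let $L_q$ be the language accepted from $q$. A \emph{finite run} $\pi$ consists of a cut $F$, letters in the nodes strictly above $F$, and states in these nodes and in $F$. It must respect the transitions and have the initial state in the root. Let $R_\pi$ be the regular language of trees $t$ that carry the letters of $\pi$ and satisfy $t.v\in L_{\pi(v)}$ for all $v\in F$. A finite run \emph{improves} $\pi$ if it extends $\pi$, and each node of its cut lies strictly below $F$ and carries an accepting state.

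\begin{lemma}[Progress Lemma]\label{lem:progress}
If $C\in\KK$ intersects $R_\pi$, then it intersects $R_{\pi'}$ for some $\pi'$ improving $\pi$.
\end{lemma}

\begin{proof}
Let $C=C_{s_0}$ in a presentation $(C_s)_{s\in S}$. Let $U_s$ be the complement of the union of those $L_q$ that are disjoint from $C_s$, and take a consistent family $(V_s)$ given by (P2). The regular language $V_{s_0}\cap R_\pi$ includes $C\cap R_\pi$, so it contains an actual tree $t$.

This tree has an accepting run $\rho$ of the B\"uchi automaton that extends $\pi$. It also has a run $\sigma$ of the presentation from $s_0$ with $t.v\in V_{\sigma(v)}$ for all $v$. By K\"onig's lemma, there is a cut $F'$ strictly below the cut of $\pi$ on which all states of $\rho$ are accepting. Restricting $t$ and $\rho$ to $F'$, we get a finite run $\pi'$ improving $\pi$.

For $v\in F'$ we have $t.v\in U_{\sigma(v)}\cap L_{\rho(v)}$. By the definition of $U_{\sigma(v)}$, the set $C_{\sigma(v)}\cap L_{\rho(v)}$ is nonempty. Combine these sets from $F'$ up to the root, using the operations $a(\cdot,\cdot)$ for the letters of $t$. The result is nonempty and included in $R_{\pi'}$. By (P1) applied along $\sigma$, it is also included in $C$.
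\end{proof}

\section{The Hierarchies Coincide}

We phrase the category argument in terms of forcing. A \emph{condition} is a nonempty member of $\KK$, and a \emph{subcondition} of $C$ is a condition included in $C$. A set of conditions is \emph{dense} if it contains a subcondition of every condition.

A descending sequence of conditions \emph{enters} a set $C\subseteq\Omega$ if one of its terms is included in $C$. It \emph{meets} a dense set if it enters one of its members. It \emph{converges} to a tree $t$ if it enters every clopen neighbourhood of $t$ in $T$ (these are regular languages). A sequence converges to at most one tree.

For $X\subseteq T$ we say that $C$ \emph{forces} $X$ if there are countably many dense sets such that every descending sequence that meets all of them and enters $C$ converges to a tree in $X$. The following properties are standard.

\begin{lemma}\label{lem:forcing}
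\leavevmode
\begin{enumerate}
\item The sets forced by $C$ are closed under supersets and countable intersections, and they are forced by all subconditions of $C$. No condition forces $\emptyset$.
\item A condition included in a clopen set $X\subseteq T$ forces $X$.
\item If each subcondition of $C$ has a subcondition forcing $X$, then $C$ forces $X$.
\item If $X$ is Borel and no subcondition of $C$ forces $X$, then $C$ forces $X^\complement$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The closure properties are immediate. No condition forces $\emptyset$, because every condition starts a descending sequence meeting any given countable family of dense sets.

(2) For each $k$, the finitely many clopen sets that fix the labels up to depth $k$ cover $\Omega$. So the conditions included in one of them form a dense set. A sequence meeting all these dense sets converges, and if it enters $X$, its limit is in $X$.

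(3) The conditions that force $X$ or are disjoint from $C$ form a dense set. A sequence that meets it and enters $C$ must enter a condition forcing $X$. Take this dense set together with the witnesses for all conditions forcing $X$. As $\KK$ is countable, this is a countable family.

(4) Call $X$ \emph{decided} if the conditions forcing $X$ or $X^\complement$ are dense. For decided sets the claim follows from (3). Clopen sets are decided by (2), and decided sets are closed under complement. Let $X=\bigcup_i X_i$ with all $X_i$ decided, and let $D$ be a condition. Either a subcondition of $D$ forces some $X_i$, and so forces $X$, or $D$ forces each $X_i^\complement$, and so forces $X^\complement$. Thus all Borel sets are decided.
\end{proof}

\begin{lemma}\label{lem:buchi}
A condition included in a B\"uchi language $L$ forces $L$.
\end{lemma}

\begin{proof}
Fix a B\"uchi automaton for $L$. For each finite run $\pi$, consider the conditions that are disjoint from $R_\pi$ or included in $R_{\pi'}$ for some $\pi'$ improving $\pi$. By the Progress Lemma they form a dense set.

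Suppose a descending sequence meets all these sets and enters $L$. Note that $L=R_{\pi_0}$, where $\pi_0$ is the finite run with the cut $\{\varepsilon\}$. By induction, the sequence enters $R_{\pi_0},R_{\pi_1},\dots$, where each $\pi_{k+1}$ improves $\pi_k$. The union of the $\pi_k$ is a tree with an accepting run, and the sequence converges to this tree.
\end{proof}

\begin{proposition}\label{prop:closure}
Let $n\geq1$ and $X\in\Pi^0_n$. If $C$ forces $X$, then so does $\cl_n(C)$.
\end{proposition}

\begin{proof}
We use induction on $n$. A closed set $X$ is the intersection of countably many clopen sets $Y_i$. We have $C\subseteq Y_i$, as otherwise the condition $C\setminus Y_i$ would force $X\setminus Y_i=\emptyset$. Since $Y_i\in\PP_1$, also $\cl_1(C)\subseteq Y_i$. So $\cl_1(C)$ forces each $Y_i$, and hence $X$.

Let $n>1$ and $X^\complement=\bigcup_i Y_i$ with $Y_i\in\Pi^0_{n-1}$. By Lemma \ref{lem:forcing}, it is enough to show that no subcondition $D$ of $\cl_n(C)$ forces any $Y_i$. Suppose $D$ does. By the induction hypothesis, $\cl_{n-1}(D)$ forces $Y_i$. It is therefore disjoint from $C$, since the intersection would be a condition forcing $X\cap Y_i=\emptyset$. By Lemma \ref{lem:compact}, some $P\in\PP_{n-1}$ contains $D$ and is disjoint from $C$. But then $P^\complement\in\SSS_{n-1}\subseteq\PP_n$ contains $C$, so it contains $\cl_n(C)$, and with it $D$. This is a contradiction.
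\end{proof}

\begin{theorem}[Separation Theorem]\label{thm:sep}
Let $A$ and $B$ be B\"uchi languages and let $n\geq1$. If some $\Pi^0_n$ set contains $A$ and is disjoint from $B$, then so does the language of some weak $(0,n)$-automaton.
\end{theorem}

\begin{proof}
Let $X$ be the given $\Pi^0_n$ set. We may assume that $A\neq\emptyset$. By Lemma \ref{lem:buchi} the condition $A$ forces $X$, and by Proposition \ref{prop:closure} so does $\cl_n(A)$. If $\cl_n(A)\cap B$ were nonempty, it would be a condition forcing both $X$ and, by Lemma \ref{lem:buchi} again, $B$. This is impossible, and Lemma \ref{lem:compact} gives the separator.
\end{proof}

\begin{corollary}\label{cor:coincide}
Let $L$ be weakly recognizable. For every $n$, $L\in\Pi^0_n$ iff $L\in\PP_n$, and $L\in\Sigma^0_n$ iff $L\in\SSS_n$. The same holds if we only assume that one of $L$ and $L^\complement$ is a B\"uchi language.
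\end{corollary}

\begin{proof}
The case $n=0$ is trivial, and Theorem \ref{thm:upper} gives the implications from right to left. For the converse, apply the Separation Theorem to $L$ and $L^\complement$, in the appropriate order. The last claim reduces to the first by Theorem \ref{thm:sw}.
\end{proof}

\section{The Price of Generality}

We turn to undecidability. From a two-counter machine $M$ we will construct a weakly recognizable language that is in $\Pi^0_3$ iff $M$ halts. The first step concerns finite trees only: we express halting as a bound on the length of monotone chains alternating between two regular languages. Alternating chains are the classical tool for the difference hierarchy, used for tree languages in \cite{bcps}, and Kuperberg \cite{kuperberg} used ordered alphabets to encode computations in an undecidable definability problem for words. Errors in the simulation are dealt with as in Mayr's work on lossy counter machines \cite{mayr}: the machine is restarted again and again, and each error uses up a finite resource.

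The machine $M$ starts in a non-halting state $\ell_0$ with both counters zero. In each non-halting state it either increments a counter, or tests a counter and decrements it if it is not zero. The next state is determined by the current state and the result of the test. The set of halting machines is complete among the recursively enumerable sets \cite{minsky}.

We simulate $M$ with five \emph{pointers} $a_1,b_1,a_2,b_2,z$. The value of the $j$th counter is $a_j-b_j$, and each step advances exactly one pointer. A \emph{header} is a triple $(\ell,e_1,e_2)$, where $\ell$ is a state of $M$ and $e_j\in\{\text{zero},\text{nonzero}\}$. If $\ell$ is not halting, the header determines the \emph{next state} and the \emph{moving pointer}. The latter is $a_j$ if $\ell$ increments the $j$th counter. If $\ell$ tests the $j$th counter, it is $b_j$ when $e_j=\text{nonzero}$, and $z$ when $e_j=\text{zero}$.

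A \emph{chart} is a finite ordered tree, of arbitrary branching, in which each node has a header and gives each pointer a value in $\{\bot,0,1,\top\}$. The values are ordered by $\bot<0<\top$ and $\bot<1<\top$, with $0$ and $1$ incomparable. We write $x\leq y$ if the charts $x$ and $y$ have the same shape and headers, and each value in $x$ is at most the corresponding value in $y$.

A node is \emph{halting} if its state is. The root of a chart is \emph{live}. A child of a live node $v$ is live, unless $v$ is not halting and the moving pointer of $v$ has the value $\top$ in $v$ and $\bot$ in the child. No other nodes are live. For $c\in\{0,1\}$, let $G_c$ be the set of charts in which the root is halting, the value $1-c$ does not occur, and each live node $v$ satisfies the following.
\begin{itemize}
\item[(G1)] For $j=1,2$, if $a_j$ has the value $c$ in $v$, then $e_j=\text{zero}$ iff $b_j$ has the value $c$ in $v$.
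\item[(G2)] If $v$ is halting, it has a child with the state $\ell_0$ in which all pointers have the value $c$.
\item[(G3)] If $v$ is not halting and $p$ is its moving pointer, then all children of $v$ have the next state and agree with $v$ on the pointers other than $p$. If moreover $p$ has the value $\top$ in $v$, then it has the value $c$ in some child of $v$.
\end{itemize}
By (G2) in the root, $G_0$ and $G_1$ are disjoint. An \emph{alternating chain} of length $m$ is a sequence $x_1\leq\dots\leq x_m$ with $x_i\in G_{i\bmod 2}$. One should think of $1,\dots,m$ as the possible positions of the pointers, with $x_i$ recording whether $i$ is before, at, or after each of them.

\begin{lemma}[Chain Lemma]\label{lem:chain}
The machine $M$ halts iff the length of alternating chains is bounded.
\end{lemma}

\begin{proof}
Suppose that $M$ halts after $N$ steps and that $x_1\leq\dots\leq x_m$ is an alternating chain with $m>N$. Say that in a given node a pointer is \emph{at $i$} if its value in $x_i$ is $i\bmod 2$. The neighbours of $x_i$ do not use this value, so the pointer then has the value $\bot$ in all earlier charts and $\top$ in all later ones.

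For $s\leq N$, say that a node \emph{represents step $s$} if it is live in all the charts, its state is the state of $M$ after $s$ steps, and each pointer is at $1+r$, where $r$ is the number of times it is advanced in these $s$ steps. In such a node the header is correct, by (G1) applied to the chart at which $a_j$ is.

Let $s<N$, and let the moving pointer be at $i$. Then $i\leq s+1<m$, and the pointer has the value $\top$ in $x_{i+1}$. By (G3), there is a child in which it is at $i+1$ and the other pointers have not moved. In no chart does its value change from $\top$ to $\bot$, so the child is live in all of them and represents step $s+1$.

Now consider a halting node that is live in all the charts, such as the root or a node representing step $N$. By (G2) for $x_1$, it has a child representing step $0$. Altogether we obtain an infinite path in a finite tree, a contradiction.

Conversely, suppose that $M$ does not halt, and fix $m\geq1$. We build a tree whose nodes are labelled with a state of $M$, a position in $\{1,\dots,m\}$ for each pointer, and a set $S\subseteq\{1,\dots,m\}$. The header of a node has $e_j=\text{zero}$ iff the positions of $a_j$ and $b_j$ are equal. The root is halting, has all positions equal to $1$, and has $S=\{1,\dots,m\}$. Children are defined as follows.
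\begin{itemize}
\item A halting node has a child for each $k\in S$, with the state $\ell_0$, all positions equal to $k$, and the same $S$.
\item A non-halting node whose moving pointer has position $i$ has a child for each $k\in S$ with $k>i$. The child has the next state, the moving pointer goes to $k$, and all numbers strictly between $i$ and $k$ are removed from $S$.
\end{itemize}

Suppose this tree has an infinite path. Each move from a non-halting node increases a position, so the path has infinitely many halting nodes. Take two consecutive ones after $S$ has stabilized. Between them, all pointers start at one element of $S$, and each move takes a pointer to the next element of $S$. Measuring distances within $S$, we see that this part of the path follows the computation of $M$ from its initial configuration. It ends in a halting state, contrary to the assumption. By K\"onig's lemma the tree is finite.

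Turn it into a chart $x_i$, for $1\leq i\leq m$, by giving a pointer with position $k$ the value $\bot$ if $i<k$, the value $i\bmod 2$ if $i=k$, and the value $\top$ if $i>k$. Then $x_1\leq\dots\leq x_m$. A node is live in $x_i$ exactly when its set $S$ contains $i$. Hence (G1)--(G3) hold by construction, and $x_i\in G_{i\bmod 2}$.
\end{proof}

Next, we represent charts by infinite trees in such a way that their order is reflected in the topology. Write $\bot,0,1,\top$ as the pairs of bits $00,01,10,11$, so that the order becomes bitwise. By the first-child next-sibling encoding, a chart becomes a finite binary tree with the bits stored in some of its leaves. The encoding with the values of the bits erased is the \emph{frame} of the chart. It depends only on the shape and the headers. We reserve special letters for the leaves of frames, so that an infinite tree begins with at most one frame. A \emph{code} of a chart is an infinite tree that begins with its frame, and in which a distinguished letter $*$ occurs strictly below a leaf storing a bit iff this bit is $1$.

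Let $K_c$ be the set of codes of charts from $G_c$. The definition of $G_c$ is a monadic second order property of a finite tree, so $K_c$ is definable in WMSO. For a chart $x$, the codes of charts $y\geq x$ form an open set, and the codes of $x$ form a Boolean combination of open sets. The trees that are not codes form a closed set. As there are countably many charts, $K_c\in\Sigma^0_2\cap\Pi^0_2$.

For a binary word $w=d_1\dots d_k$, let $t_w=t.0d_10d_2\dots0d_k1$. These subtrees of $t$ are pairwise disjoint. Call $t$ \emph{coloured} if each $t_w$ is in $K_0\cup K_1$, and define the \emph{colour} $c(w)$ by $t_w\in K_{c(w)}$. A word $w$ is \emph{uniform} if all its extensions, including $w$ itself, have the same colour. Let $L_M$ be the set of coloured trees such that for every word $w$
\begin{itemize}
\item[(L1)] $c(w0)=c(w)$,
\item[(L2)] $w0$ is uniform iff $w1$ is uniform,
\item[(L3)] some extension of $w$ is uniform.
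\end{itemize}
This is a WMSO definition, so a weak automaton for $L_M$ can be computed from $M$.

\begin{proposition}\label{prop:easy}
If $M$ halts, then $L_M\in\Pi^0_3$.
\end{proposition}

\begin{proof}
For a chart $x$, let $h(x)\geq0$ be the greatest length of an alternating chain whose members are all $\leq x$. By the Chain Lemma, $h$ is bounded. If $x\in G_c$, then $h(x)\equiv c\pmod 2$, for otherwise we could append $x$ to a longest chain.

For a coloured tree $t$, let $H(w)$ be the maximum of $h$ over the charts coded by the trees $t_{w'}$, where $w'$ extends $w$. The function $H$ does not increase along extensions. If $w$ is uniform, then $H(w)\equiv c(w)\pmod 2$. We claim that for coloured trees satisfying (L1) and (L2), condition (L3) holds for all $w$ iff the following does:
\begin{itemize}
\item[(L3$'$)] $w$ is uniform, or $H(w')\neq H(w)$ for some extension $w'$ of $w$.
\end{itemize}

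Assume (L3$'$). Given a word, take its extension $w$ with the least value of $H$. Then $H$ is constant on the extensions of $w$, so $w$ is uniform.

Assume (L3), and let $w$ be non-uniform. A shortest uniform extension of $w$ has the form $w'd$, where $w'$ extends $w$ and is not uniform. By (L2), both $w'0$ and $w'1$ are uniform. Their colours differ, since otherwise $w'$ would be uniform by (L1). Hence $H(w'0)\neq H(w'1)$, and one of these numbers differs from $H(w)$. The claim is proved.

It remains to count quantifiers. The coloured trees form a $\Pi^0_2$ set, and we work inside it. For a fixed $w$, uniformity is a $\Pi^0_2$ property. The property $H(w)\geq j$ is open. Since $H$ has a bound independent of $t$, the property $H(w')\neq H(w)$ is a finite Boolean combination of open ones. Thus, for a fixed $w$, each of (L1), (L2), (L3$'$) is a Boolean combination of $\Pi^0_2$ properties. Their conjunction over all $w$ is in $\Pi^0_3$.
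\end{proof}

\begin{proposition}\label{prop:hard}
If $M$ does not halt, then $L_M$ is $\Sigma^0_3$-hard.
\end{proposition}

\begin{proof}
Let $X\subseteq2^\omega$ be in $\Sigma^0_3$. Its complement is the intersection of a decreasing sequence of $\Sigma^0_2$ sets. Each of them is a countable disjoint union of closed sets, because an open subset of $2^\omega$ is a countable disjoint union of clopen sets. Listing the pieces of all these decompositions, we get closed sets $F_1,F_2,\dots$ such that $y\in X$ iff $y\in F_i$ for only finitely many $i$.

For $y\in2^\omega$ define a colouring by
\[ c_y(d_1\dots d_k)=|\{i\leq k : d_i=1,\ y\in F_i\}|\bmod 2 . \]
It satisfies (L1). A word of length $k$ is uniform iff $y\notin F_i$ for all $i>k$. So (L2) holds, and (L3) holds iff $y\in X$. To finish, it is enough to produce for each word $w$, continuously in $y$, a tree $t_w\in K_{c_y(w)}$.

Write $F_i$ as the intersection of a decreasing sequence of clopen sets $F_{i,s}$, $s\geq0$. Define $c_{y,s}(w)$ like $c_y(w)$, with $F_{i,s}$ in place of $F_i$. As $s$ grows, $c_{y,s}(w)$ changes at most $|w|$ times and stabilizes at $c_y(w)$. By the Chain Lemma we can fix an alternating chain $x_1\leq\dots\leq x_{|w|+2}$. Let $j(0)\in\{1,2\}$ have the parity of $c_{y,0}(w)$, and let $j(s)$ grow by one at each change of $c_{y,s}(w)$.

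Let $t_w$ begin with the common frame of the chain. At depth $s+1$ below a leaf storing a bit, write $*$ if this bit is $1$ in $x_{j(s)}$. Fill all remaining nodes with some other fixed letter. Every label depends on finitely many clopen properties of $y$, so the construction is continuous. Since the chain is increasing, $t_w$ is a code of $x_j$ for $j=\lim_s j(s)$, and $j\equiv c_y(w)\pmod 2$.
\end{proof}

Putting the two halves of the paper together, we obtain our main result.

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item For every $n$, a weakly recognizable language is in $\Pi^0_n$ iff it is recognized by a weak $(0,n)$-automaton, and it is in $\Sigma^0_n$ iff it is recognized by a weak $(1,n+1)$-automaton.
\item For a fixed $n$, the problem whether the language of a given weak automaton is in $\Pi^0_n$ is decidable if $n\leq2$. If $n\geq3$, it is complete among the recursively enumerable problems. The same holds for $\Sigma^0_n$.
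\item For a fixed $n\geq3$, no computable function of the size of a weak automaton recognizing a $\Pi^0_n$ language bounds the number of states of the smallest equivalent weak $(0,n)$-automaton.
\end{enumerate}
\end{theorem}

\begin{proof}
Item (1) is Corollary \ref{cor:coincide}, and the decidable cases of (2) are Theorem \ref{thm:low}. By (1), the problem in (2) is recursively enumerable for each $n$: go through all weak $(0,n)$-automata and test them for equivalence with the given one.

For hardness, put $L_3=\forall L_M$ and $L_{n+1}=\forall(L_n^\complement)$. Weak automata for these languages can be computed from $M$. If $M$ halts, then Proposition \ref{prop:easy} and induction give $L_n\in\Pi^0_n$ for all $n\geq3$. If it does not, then Proposition \ref{prop:hard} and induction show that $L_n$ is $\Pi^0_{n+1}$-hard. So $L_n\in\Pi^0_n$ iff $M$ halts. The claim for $\Sigma^0_n$ follows by complementation.

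Finally, a computable bound as in (3) would leave only finitely many automata to test, and the problem in (2) would be decidable.
\end{proof}

We have not proved item (1) for arbitrary regular languages. By Theorem \ref{thm:main}, that extension is equivalent to the statement that every regular language of finite Borel rank is weakly recognizable, which we leave open.

\end{document}
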